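\documentclass[11pt, reqno]{amsart}
\usepackage{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Subadditivity of frequencies]{Subadditivity of frequencies\\ and sharp bounds for eigenvalue ratios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every open subset of $\R^n$ and every nonnegative potential, it is shown that the square roots of the Dirichlet eigenvalues form a subadditive sequence, and that the Neumann eigenvalues satisfy $\sqrt{\lambda^N_{k+l}}\le\sqrt{\lambda^N_k}+\sqrt{\lambda^D_l}$. This carries the one-dimensional ratio theorem of Ashbaugh and Benguria to all dimensions and contains Friedlander's inequality as the case $k=0$. Both inequalities hold on every manifold that splits off a line, and in this class they are sharp for all indices in every dimension. On a complete weighted manifold of nonnegative Bakry-\'Emery Ricci curvature and infinite measure, every bounded open set satisfies $\lambda^D_k\le(2k-1)^2\lambda^D_1$, and this constant is best possible. For closed manifolds of nonnegative Ricci curvature subadditivity fails: we construct one with $\lambda_4>4\lambda_2$.
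\end{abstract}

\maketitle

\section{Introduction}

Consider a connected Riemannian manifold $M$ carrying a measure $d\mu=e^{-V}d\mathrm{vol}_M$, with $V$ smooth and $\mu(M)$ possibly infinite. Let $\Omega\subseteq M$ be open and let $q\geq0$ be a locally bounded measurable function on $M$. We write
\[
\lambda_1^D\le\lambda_2^D\le\cdots\qquad\text{and}\qquad\lambda_0^N\le\lambda_1^N\le\cdots
\]
for the Dirichlet and Neumann eigenvalues of $-\Delta_\mu+q$ on $\Omega$. The Neumann list starts at index $0$. If the spectrum is not discrete, these symbols denote the min-max values. We say that $(M,\mu)$ \emph{splits off a line} if $M$ is a Riemannian product $\R\times M'$ and $V$ does not depend on the first coordinate. Euclidean space is an example. By the Cheeger-Gromoll theorem \cite{CG}, so is every complete manifold of nonnegative Ricci curvature that contains a line. Our main result is the following.

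\begin{thm}\label{thm:Main}
Suppose that $(M,\mu)$ splits off a line. For every open set $\Omega\subseteq M$ and every potential $q\ge0$, we have
\begin{align}
\sqrt{\lambda^D_{k+l}}&\le\sqrt{\lambda^D_k}+\sqrt{\lambda^D_l}\qquad(k\ge1,\ l\ge1),\label{eq:DD}\\
\sqrt{\lambda^N_{k+l}}&\le\sqrt{\lambda^N_k}+\sqrt{\lambda^D_l}\qquad(k\ge0,\ l\ge1).\label{eq:ND}
\end{align}
In particular, for all $k,l\ge1$,
\begin{equation}\label{eq:ceil}
\lambda_k^D\le\lceil k/l\rceil^2\,\lambda_l^D .
\end{equation}
\end{thm}

Dimension-free bounds for eigenvalue ratios were first studied on closed manifolds of nonnegative Bakry-\'Emery Ricci curvature. There Funano and Shioya \cite{FS} bounded $\lambda_k/\lambda_1$ by a function of $k$ alone, Funano \cite{Fun13} made the bound exponential, and Liu \cite{Liu} reached the optimal order with $\lambda_k\le641k^2\lambda_1$. Two questions come next: what are the exact constants, and how does $\lambda_k$ compare with an arbitrary $\lambda_l$? For Neumann eigenvalues of convex domains, Tang and Zhang \cite{TZ} recently obtained the sharp bounds for $\lambda_2/\lambda_1$ and $\lambda_3/\lambda_1$. Funano \cite{Fun26} compared two arbitrary eigenvalues of such domains, with constants that are not sharp.

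The model for a complete answer is a theorem of Ashbaugh and Benguria \cite{AB}, who proved (\ref{eq:ceil}) on an interval by means of Pr\"ufer angles. Theorem \ref{thm:Main} removes the restriction to one dimension, and it replaces the ratio bound by an additive law that also controls differences of frequencies. The Neumann half needs no convexity or regularity of $\partial\Omega$. When $q=0$ and $\mu(\Omega)<\infty$, its case $k=0$ reads $\lambda_l^N\le\lambda_l^D$, which is Friedlander's inequality \cite{Fri,Fil}.

None of the three inequalities can be improved, in any dimension and for any pair of indices.

\begin{example}\label{ex:cylinder}
Let $M=\R\times M'$ with $M'$ a flat torus, let $q=0$, and fix $k,l$. If $L$ is large, the eigenvalues of $\Omega=(0,L)\times M'$ with index $j\le k+l$ are $\lambda_j^D=\lambda_j^N=(j\pi/L)^2$. So (\ref{eq:DD}) and (\ref{eq:ND}) are equalities. For a disjoint union of $l$ copies of $\Omega$, (\ref{eq:ceil}) is an equality.
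\end{example}

We do not claim optimality within the smaller class of domains in $\R^n$ with $n\ge2$. For such domains the commutator inequalities descending from Payne, P\'olya and Weinberger \cite{PPW}, such as those in \cite{HS,CY07,CZY}, give Dirichlet bounds that improve with $n$. They are stronger than (\ref{eq:ceil}) when $n$ or $k/l$ is large.

A manifold of nonnegative curvature need not contain a line, and the constants change when it does not. Our second theorem finds the exact bound for $\lambda^D_k/\lambda^D_1$ in the case complementary to that of \cite{Liu}, namely when the measure is infinite. This covers every complete noncompact manifold of nonnegative Ricci curvature.

\begin{thm}\label{thm:Open}
Let $(M,\mu)$ be complete, with nonnegative Bakry-\'Emery Ricci curvature and $\mu(M)=\infty$. For every bounded open set $\Omega\subset M$, every potential $q\ge0$ and all $k,l\ge1$, we have
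\begin{align}
\lambda_k^D&\le(2k-1)^2\,\lambda_1^D,\label{eq:odd}\\
\lambda_k^D&\le400\,\lceil k/l\rceil^2\,\lambda_l^D.\label{eq:400}
\end{align}
\end{thm}

Again nothing is assumed about $\partial\Omega$. By contrast, the universal Dirichlet inequalities of \cite{ChC,CY09} for general manifolds contain constants coming from an isometric immersion. The hypothesis on the measure cannot be dropped: if one removes a shrinking ball from a closed manifold of dimension at least two, then $\lambda_1^D\to0$ while $\lambda_2^D$ stays bounded below. The number $400$ is not optimal, but the order in (\ref{eq:400}) is, by Example \ref{ex:cylinder}. The constant in (\ref{eq:odd}) is sharp for every $k$ in every dimension $n\ge2$.

\begin{example}\label{ex:cigar}
Give $\R^n$ the metric $dr^2+w(r)^2g_{S^{n-1}}$, where $w$ is smooth and concave, $w(r)=r$ near $0$, and $w$ is constant for $r\ge1$. The sectional curvature is nonnegative. Let $\Omega=\{r<R\}$ and $q=0$. A quarter cosine wave on $[1,R]$, extended by a constant to $[0,1]$, shows that $\lambda_1^D\le\pi^2/(4(R-1)^2)$.

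The nonradial eigenvalues are bounded below independently of $R$. For radial $u$ vanishing at $r=R$, the $L^2$ mass of $u$ on $\{r<1\}$ is at most $CR\int|\nabla u|^2$. Comparison with the Neumann-Dirichlet problem on $[1,R]$ therefore gives $1/\lambda_k^D\le4R^2/((2k-1)^2\pi^2)+CR$ for large $R$. Hence $\lambda_k^D/\lambda_1^D\to(2k-1)^2$ as $R\to\infty$.
\end{example}

It remains to ask whether the frequencies of a closed manifold of nonnegative curvature are subadditive. This is true for the circle, and also for the Neumann problem on an interval with a log-concave weight (Corollary \ref{cor:1D}). It would give the Ashbaugh-Benguria bound $\lambda_k\le\lceil k/l\rceil^2\lambda_l$ in the setting of \cite{Liu}. Both statements are false in general.

\begin{thm}\label{thm:Closed}
There is a closed Riemannian manifold of nonnegative Ricci curvature whose Laplace eigenvalues $0=\lambda_0<\lambda_1\le\cdots$ satisfy $\lambda_4>4\lambda_2$.
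\end{thm}

\subsection{An approach via modulation}
Let $\theta$ be the coordinate along the line. Suppose that $f$ has frequency at most $a$ and $g$ has frequency at most $b$. On the line itself, multiplication by $e^{ib\theta}$ and $e^{-ia\theta}$ moves the two frequency bands to $[b-a,a+b]$ and $[-a-b,b-a]$, and these tile $[-a-b,a+b]$. This suggests the test function
\[
u=e^{ib\theta}f+e^{-ia\theta}g .
\]
Eigenfunctions of a domain are not band-limited, so the picture is not a proof. The first ingredient is an exact identity (Lemma \ref{lem:identity}), which shows that Rayleigh quotients nevertheless behave as if they were. It also shows that $(f,g)\mapsto u$ loses no dimension. For constant $f$, the function $u$ is, up to a unimodular factor, a Dirichlet function plus a plane wave. This is the test function in Filonov's proof \cite{Fil} of Friedlander's inequality.

The second ingredient, used for Theorem \ref{thm:Open}, is a function $\theta$ with $|\nabla\theta|=1$ and $\Delta_\mu\theta\ge0$. Without weights, a Busemann function has these properties \cite{CG}. For general weights we obtain a substitute from Klartag's needle decomposition \cite{Kla}. Pushing the ground state forward by $\theta$ gives a one-dimensional problem, which we treat by a Pr\"ufer comparison modelled on \cite{AB}.

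Theorem \ref{thm:Closed} starts from the equilateral triangle, whose Neumann eigenvalues satisfy $\lambda_4=4\lambda_2$ exactly. Making the triangle slightly hyperbolic raises this ratio. A convex weight restores nonnegative curvature at a smaller cost.

\subsection{Applications}
Theorem \ref{thm:Main} bounds every gap between consecutive Neumann frequencies of an arbitrary Euclidean domain in terms of the inradius. It also gives subadditivity in hyperbolic space, once the bottom of the spectrum is subtracted. The bounds of Theorem \ref{thm:Open} hold on all Cartan-Hadamard manifolds as well, with no lower curvature bound. See Section \ref{sec:app}.

\section{Preliminaries}\label{sec:prelim}

We use $\Delta_\mu=\Delta-\langle\nabla V,\nabla\cdot\rangle$ and $\Ric_\mu=\Ric+\Hess V$. Norms are taken in $L^2(\Omega,\mu)$. For $a>0$ put
\[
\E(f)=\int_\Omega\big(|\nabla f|^2+q|f|^2\big)\,d\mu,\qquad Q_a(f)=\E(f)-a^2\|f\|^2 .
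\]
Let $W$ be the space of $f\in H^1(\Omega,\mu)$ with $\E(f)<\infty$, normed by $(\E(f)+\|f\|^2)^{1/2}$. Let $W_0$ be the closure of $C_c^\infty(\Omega)$ in $W$. Real and complex scalars give the same min-max values, and we use the min-max principle in the following form.

\begin{lemma}\label{lem:minmax}
If $Q_a$ is negative definite on a $k$-dimensional subspace of $W_0$, then $\lambda_k^D\le a^2$. Conversely, if $\lambda_k^D<a^2$, then such a subspace exists inside $C_c^\infty(\Omega)$. The same holds for $\lambda_k^N$ with $(k+1)$-dimensional subspaces of $W$.
\end{lemma}

\begin{definition}
A Lipschitz function $\theta:M\to\R$ with $|\nabla\theta|=1$ a.e.\ in $\Omega$ is a \emph{subharmonic coordinate} on $\Omega$ if
\[
\int_\Omega\langle\nabla\theta,\nabla\psi\rangle\,d\mu\le0
\]
for every nonnegative Lipschitz $\psi$ with compact support in $\Omega$. It is a \emph{harmonic coordinate} if equality always holds. We write $\partial f=\langle\nabla\theta,\nabla f\rangle$.
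\end{definition}

By the co-area formula, the preimage in $\Omega$ of a null subset of $\R$ under $\theta$ is null. So the chain rule applies to Lipschitz functions of $\theta$.

\begin{lemma}\label{lem:parts}
Let $\theta$ be a subharmonic coordinate and let $\Xi:\R\to[0,\infty)$ be bounded and Lipschitz. Every real $f\in W_0$ satisfies
\[
\int_\Omega\big(\Xi'(\theta)f^2+2\,\Xi(\theta)f\,\partial f\big)\,d\mu\le0 .
\]
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(\Omega)$ take $\psi=\Xi(\theta)f^2$. The general case follows by density.
\end{proof}

A \emph{transport ray} of a $1$-Lipschitz function $\theta$ is a maximal geodesic segment along which $\theta$ increases at unit speed. We call its relative interior a \emph{needle}. At a point of a needle, $\theta$ is differentiable, $\nabla\theta$ is the unit tangent, and no other transport ray passes through. We need the following theorem from \cite[Chapter 1]{Kla}.

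\begin{thm}[Klartag]\label{thm:needle}
Let $(M,\mu)$ be complete with $\Ric_\mu\ge0$. Let $F$ be a bounded measurable function with bounded support and $\int F\,d\mu=0$. There is a function $\theta$ maximizing $\int F\theta\,d\mu$ among $1$-Lipschitz functions, and its needles cover $\{F\ne0\}$ up to a null set. The restriction of $\mu$ to the union of the needles disintegrates into measures $\mu_I$ on the needles $I$. For almost every $I$, the measure $\mu_I$ has a smooth positive log-concave density with respect to arclength, and $\int F\,d\mu_I=0$.
\end{thm}

\section{Proof of Theorem \ref{thm:Main}}\label{sec:main}

If $(M,\mu)$ splits off a line, then the first coordinate is a harmonic coordinate on every open set. It therefore suffices to prove the following statement.

\begin{thm}\label{thm:harmonic}
If $\Omega$ has a harmonic coordinate, then \eqref{eq:DD}, \eqref{eq:ND} and \eqref{eq:ceil} hold for every $q\ge0$.
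\end{thm}

The proof rests on one identity. Functions in this section are complex valued.

\begin{lemma}\label{lem:identity}
Let $\theta$ be a harmonic coordinate, $a,b>0$ and $c=a+b$. For $f\in W$ and $g\in C_c^\infty(\Omega)$ put
\[
F=e^{ib\theta}f,\quad G=e^{-ia\theta}g,\quad X=e^{ib\theta}\nabla f,\quad Y=e^{-ia\theta}\nabla g,\quad u=F+G .
\]
Then
\begin{multline}\label{eq:identity}
\frac ca\,Q_a(f)+\frac cb\,Q_b(g)-Q_c(u)\\
=\frac1{ab}\int_\Omega\Big(\big|bX-aY-iab\,u\nabla\theta\big|^2+q\,|bF-aG|^2\Big)\,d\mu .
\end{multline}
\end{lemma}

\begin{proof}
For any two complex vectors or scalars $A,B$,
\begin{equation}\label{eq:parallel}
\frac ca|A|^2+\frac cb|B|^2-|A+B|^2=\frac{|bA-aB|^2}{ab}.
\end{equation}
With $(A,B)=(F,G)$, this matches the terms containing $q$. We may thus assume that $q=0$.

Let $X_\theta$ and $Y_\theta$ be the components of $X$ and $Y$ along the unit vector $\nabla\theta$. Since $\nabla u=X+Y+i(bF-aG)\nabla\theta$, we have
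\[
|\nabla u|^2=|X+Y|^2+|bF-aG|^2+2\Im\big[(X_\theta+Y_\theta)(b\bar F-a\bar G)\big].
\]
Expanding the squares gives
\[
c^2|u|^2-ca|F|^2-cb|G|^2-|bF-aG|^2=ab|u|^2+2c^2\Re(F\bar G).
\]
Combine these two formulas with (\ref{eq:parallel}) for $(A,B)=(X,Y)$. The integrand on the left of (\ref{eq:identity}) becomes
\[
I=\frac{|bX-aY|^2}{ab}-2\Im\big[(X_\theta+Y_\theta)(b\bar F-a\bar G)\big]+ab|u|^2+2c^2\Re(F\bar G).
\]
The function $F\bar G$ lies in $H^1$ and has compact support in $\Omega$. As $\theta$ is harmonic, the integral of $\partial(F\bar G)$ vanishes. From $\partial F=X_\theta+ibF$ and $\partial\bar G=\bar Y_\theta+ia\bar G$ we get
\[
\Im\partial(F\bar G)=\Im\big[X_\theta\bar G-Y_\theta\bar F\big]+c\Re(F\bar G).
\]
Moreover,
\[
(X_\theta+Y_\theta)(b\bar F-a\bar G)+c\,(X_\theta\bar G-Y_\theta\bar F)=(bX_\theta-aY_\theta)\,\bar u .
\]
Therefore
\begin{align*}
I-2c\Im\partial(F\bar G)&=\frac{|bX-aY|^2}{ab}-2\Im\big[(bX_\theta-aY_\theta)\bar u\big]+ab|u|^2\\
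&=\frac1{ab}\big|bX-aY-iab\,u\nabla\theta\big|^2 .
\end{align*}
Integration over $\Omega$ yields (\ref{eq:identity}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:harmonic}]
Choose $a>\sqrt{\lambda_k^N}$ and $b>\sqrt{\lambda_l^D}$, and put $c=a+b$. Lemma \ref{lem:minmax} gives a subspace $A\subset W$ of dimension $k+1$ on which $Q_a$ is negative definite. It also gives a subspace $B\subset C_c^\infty(\Omega)$ of dimension $l$ on which $Q_b$ is negative definite. Consider the linear map
\[
A\oplus B\to W,\qquad(f,g)\mapsto u=e^{ib\theta}f+e^{-ia\theta}g .
\]
For $(f,g)\neq(0,0)$, Lemma \ref{lem:identity} gives
\[
Q_c(u)\le\frac caQ_a(f)+\frac cbQ_b(g)<0 .
\]
In particular $u\ne0$. The map is thus injective, and $Q_c$ is negative definite on its image, which has dimension $k+l+1$. Hence $\lambda^N_{k+l}\le(a+b)^2$. Letting $a$ and $b$ decrease to their lower limits proves (\ref{eq:ND}).

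For (\ref{eq:DD}), take $a>\sqrt{\lambda_k^D}$ and choose $A\subset C_c^\infty(\Omega)$ of dimension $k$. The image now lies in $W_0$ and has dimension $k+l$.

Finally, induction on $j$ gives $\lambda^D_{jl}\le j^2\lambda_l^D$. Taking $j=\lceil k/l\rceil$ proves (\ref{eq:ceil}).
\end{proof}

\section{Proof of Theorem \ref{thm:Open}}\label{sec:open}

Functions in this section are real valued. We prove the two bounds in the presence of a subharmonic coordinate, and then construct such a coordinate. In the next statement the density of $\mu$ need only be continuous and positive.

\begin{thm}\label{thm:subharmonic}
If $\Omega$ is relatively compact and has a subharmonic coordinate $\theta$, then \eqref{eq:odd} and \eqref{eq:400} hold for every $q\ge0$.
\end{thm}

\begin{proof}[Proof of \eqref{eq:odd}]
Let $k\geq 2$, write $\lambda=\lambda_1^D$, and fix $b>\sqrt\lambda$. Set
\[
N=2k-1,\qquad c=Nb,\qquad\kappa=c^2-b^2 .
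\]
Let $f\in W_0$ be a first eigenfunction. Throughout, $\eps>0$ is small in terms of $k$, $b$ and $\lambda$.

\smallskip\noindent\emph{Step 1: a one-dimensional problem.}
Let $\eta(t)=e^{-|t|/\eps}/(2\eps)$ and define
\[
w(s)=\int_\Omega\eta(s-\theta)f^2\,d\mu,\qquad J(s)=\int_\Omega\eta(s-\theta)f\,\partial f\,d\mu .
\]
Both functions are $C^1$, because the level sets of $\theta$ are null, and $w>0$. Lemma \ref{lem:parts} with $\Xi=\eta(s-\cdot)$ gives $w'\ge2J$. Testing the eigenvalue equation against $\eta(s-\theta)f$ and using the Cauchy-Schwarz inequality gives
\[
J'=\int_\Omega\eta(s-\theta)\big(|\nabla f|^2+qf^2\big)\,d\mu-\lambda w\ge\frac{J^2}{w}-\lambda w .
\]
Put $y=J/w$. The two inequalities show that the continuous functions
\[
m=\frac{w'}w-2y,\qquad p=y'+y^2+my+b^2=\frac{J'}w-y^2+b^2
\]
are nonnegative.

Choose $s_\pm$ with $\theta(\Omega)\subset(s_-,s_+)$. On $[s_+,\infty)$, both $w$ and $J$ are multiples of $e^{-s/\eps}$. On $(-\infty,s_-]$ they are multiples of $e^{s/\eps}$. So $y$ is constant on each of these half-lines, and the inequalities $w'\ge2J$ and $J'\ge-\lambda w$ give
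\begin{equation}\label{eq:tails}
y(s_+)\le-\frac1{2\eps},\qquad y(s_-)\ge-\eps\lambda .
\end{equation}

\smallskip\noindent\emph{Step 2: comparison of angles.}
Define $x\in(-\pi/2,\pi/2)$ by $y=-b\tan x$. The definition of $p$ becomes
\begin{equation}\label{eq:x}
x'=b-\frac pb\cos^2x-\frac m2\sin2x .
\end{equation}
By (\ref{eq:tails}), $x(s_+)=\pi/2-\delta$ with $0<\delta\le2b\eps$. Let $s_0$ be the largest zero of $x$. If $x$ has no zero, let $s_0=s_-$. In both cases $x\ge0$ on $[s_0,s_+]$, and $x_0=x(s_0)$ satisfies $0\le x_0\le\eps\lambda/b$.

Let $\varphi$ solve
\begin{equation}\label{eq:phi}
(w\varphi')'+\kappa w\varphi=0,\qquad\varphi(s_0)=1,\quad\varphi'(s_0)=b\tan x_0-c\tan(Nx_0).
\end{equation}
The function $\omega=\varphi'+y\varphi$ satisfies
\[
\varphi'=\omega-y\varphi,\qquad\omega'=-(m+y)\omega+(p-c^2)\varphi .
\]
Write $\varphi=\rho\cos\xi$ and $\omega=-c\rho\sin\xi$, with $\rho>0$, $\xi$ continuous and $\xi(s_0)=Nx_0$. Then
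\begin{equation}\label{eq:xi}
\xi'=c-\frac pc\cos^2\xi-\frac m2\sin2\xi .
\end{equation}
Since $N$ is odd, for $0\le x\le\pi/2$ we have
\[
|\cos Nx|\le N\cos x,\qquad\sin2Nx\le N\sin2x .
\]
Together with (\ref{eq:x}) and $p,m\ge0$, these show that $Nx$ is a subsolution of (\ref{eq:xi}) on $[s_0,s_+]$. Consequently
\begin{equation}\label{eq:winding}
\xi(s_+)\ge Nx(s_+)=\left(k-\tfrac12\right)\pi-N\delta .
\end{equation}
The zeros of $\varphi$ are the points where $\xi\in\pi/2+\pi\mathbb Z$, and $\xi'=c>0$ at such points. Also $0\le\xi(s_0)<\pi/2$ and $N\delta<\pi/2$. So $\varphi$ has at least $k-1$ zeros in $(s_0,s_+)$. Call the first ones $z_1<\dots<z_{k-1}$.

If there is a $k$-th zero in $(s_0,s_+]$, call it $s_1$. Otherwise put $s_1=s_+$. In the latter case $\xi(s_+)<(k-\frac12)\pi$, and (\ref{eq:winding}) gives
\begin{equation}\label{eq:right}
\frac{\varphi'(s_+)}{\varphi(s_+)}=-c\tan\xi(s_+)-y(s_+)\le b\cot\delta-c\cot N\delta=\frac{\kappa\delta}{3b}+O(\delta^3)\le\kappa\eps .
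\end{equation}
At the left end, since $\lambda<b^2$,
\begin{equation}\label{eq:left}
-\varphi'(s_0)=\frac{\kappa x_0}{b}+O(x_0^3)\le\kappa\eps ,
\end{equation}
and $\varphi'(s_0)=0$ unless $s_0=s_-$.

The points $z_1,\dots,z_{k-1}$ divide $[s_0,s_1]$ into $k$ intervals. Let $\varphi_1,\dots,\varphi_k$ be the restrictions of $\varphi$ to them. Extend $\varphi_1$ by the constant $\varphi(s_0)$ to the left of $s_0$, extend $\varphi_k$ by the constant $\varphi(s_1)$ to the right of $s_1$, and extend by zero elsewhere. We claim that
\begin{equation}\label{eq:oneD}
\int_\R(\psi')^2w\,ds\le\kappa\int_\R\psi^2w\,ds\qquad\text{for all }\psi\in S:=\operatorname{span}(\varphi_1,\dots,\varphi_k).
\end{equation}
The supports overlap only in points, so it is enough to check each $\varphi_j$. By (\ref{eq:phi}), the integral of $((\varphi')^2-\kappa\varphi^2)w$ over one of the $k$ intervals equals the increment of $w\varphi\varphi'$. This boundary term vanishes except possibly at $s_0=s_-$ and at $s_1=s_+$. There, by (\ref{eq:left}) and (\ref{eq:right}), it contributes at most $\kappa\eps\,w(s_\pm)\varphi(s_\pm)^2$. The constant extension over the adjacent half-line contributes exactly the negative of this amount, because the integral of $w$ over that half-line is $\eps w(s_\pm)$. This proves (\ref{eq:oneD}).

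\smallskip\noindent\emph{Step 3: return to $\Omega$.}
For $\psi\in S$ put $\tilde\psi=\psi*\eta$ and $u=\tilde\psi(\theta)f\in W_0$. Test the eigenvalue equation against $\tilde\psi(\theta)^2f$ and apply Jensen's inequality. This gives
\[
\E(u)-\lambda\|u\|^2=\int_\Omega\tilde\psi'(\theta)^2f^2\,d\mu\le\int_\R(\psi')^2w\,ds\le\kappa\int_\R\psi^2w\,ds .
\]
The probability density $\eta$ satisfies the Poincar\'e inequality with constant $4\eps^2$ \cite{BL}. Apply it to $\psi(\theta+\cdot)$ and integrate against $f^2d\mu$:
\[
\|u\|^2\ge\int_\R\psi^2w\,ds-4\eps^2\int_\R(\psi')^2w\,ds\ge(1-4\eps^2\kappa)\int_\R\psi^2w\,ds .
\]
Thus $\psi\mapsto u$ is injective and $\lambda_k^D\le\lambda+\kappa/(1-4\eps^2\kappa)$. Let $\eps\to0$ and then $b\to\sqrt\lambda$. We obtain $\lambda_k^D\le N^2\lambda$.
\end{proof}

For (\ref{eq:400}) we use that a function of low energy is almost equidistributed with respect to $\theta$ modulo a short period.

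\begin{lemma}\label{lem:periodic}
Let $\theta$ be a subharmonic coordinate. Let $\chi:\R\to\R$ be bounded, measurable and $P$-periodic, with mean $\bar\chi$. Every $f\in W_0$ satisfies
\[
\int_\Omega\chi(\theta)f^2\,d\mu\le\bar\chi\|f\|^2+2\|f\|\,\|\nabla f\|\int_0^P(\chi-\bar\chi)_+\,dt .
\]
\end{lemma}

\begin{proof}
Let $\Xi$ be the primitive of $\chi-\bar\chi$ with minimum $0$. It is periodic, and its maximum is at most $\int_0^P(\chi-\bar\chi)_+\,dt$. Now apply Lemma \ref{lem:parts}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:400}]
Let $j=\lceil k/l\rceil$ and $b>\sqrt{\lambda_l^D}$. Choose an $l$-dimensional space $B\subset W_0$ on which $Q_b$ is negative definite. Put
\[
P=\frac1{4b},\qquad\ell=\frac Pj,\qquad c=20jb,\qquad\Gamma=\frac{10}9\Big(\frac\pi\ell\Big)^2\le176j^2b^2 .
\]
For $0\le i<j$, let $\varphi_i(t)=|\sin(\pi t/\ell)|$ on $[i\ell,(i+1)\ell]+P\mathbb Z$, and $\varphi_i=0$ elsewhere. Let $f\in B$ with $\|f\|=1$. The inequality $(s+t)^2\le10s^2+\frac{10}9t^2$ gives
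\[
Q_c\big(\varphi_i(\theta)f\big)\le10b^2+\int_\Omega\chi(\theta)f^2\,d\mu,\qquad\chi=\tfrac{10}9(\varphi_i')^2-c^2\varphi_i^2 .
\]
Here $\bar\chi=(\Gamma-c^2)/(2j)\le-112jb^2$, and $\int_0^P(\chi-\bar\chi)_+\,dt\le\Gamma\ell/2+P|\bar\chi|$. Lemma \ref{lem:periodic} yields
\[
\int_\Omega\chi(\theta)f^2\,d\mu\le-\frac{|\bar\chi|}2+\frac{\Gamma}{4j}\le-12jb^2 .
\]
So $Q_c(\varphi_i(\theta)f)<0$. Each space $\varphi_i(\theta)B$ therefore has dimension $l$, and $Q_c$ is negative definite on it. Functions from different spaces have disjoint supports up to null sets. Hence $\lambda_k^D\le\lambda_{jl}^D\le400j^2b^2$, and we let $b\to\sqrt{\lambda_l^D}$.
\end{proof}

Curvature enters only through the next lemma.

\begin{lemma}\label{lem:coordinate}
Let $(M,\mu)$ and $\Omega$ be as in Theorem \ref{thm:Open}, and let $\eps>0$. There is a $1$-Lipschitz function $\theta$ with $|\nabla\theta|=1$ a.e.\ in $\Omega$ such that
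\begin{equation}\label{eq:almost}
\int_\Omega\langle\nabla\theta,\nabla\psi\rangle\,d\mu\le\eps\int_\Omega\psi\,d\mu
\end{equation}
for all nonnegative Lipschitz $\psi$ with compact support in $\Omega$.
\end{lemma}

\begin{proof}
Let $B$ be an open ball containing the $1$-neighborhood of $\Omega$. Choose $R>1+\diam B$ with $e^{-\eps(R-1)}<\eps$. Since $\mu(M)=\infty$, there is a bounded Borel set $E$ at distance at least $R$ from $B$ with $\mu(E)=\mu(B)$. Apply Theorem \ref{thm:needle} to $F=\mathbf 1_E-\mathbf 1_B$. The needles cover almost all of $B$, so $|\nabla\theta|=1$ a.e.\ in $\Omega$. We parametrize needles by arclength in the direction of increasing $\theta$.

By Kantorovich duality, there is a coupling of $\mu|_B$ and $\mu|_E$ concentrated on pairs $(x,y)$ with $\theta(y)-\theta(x)=d(x,y)$. Thus almost every point of $B$ is followed on its transport ray by a point of $E$. Likewise, almost every point of $E$ is preceded on its ray by a point of $B$. A minimizing geodesic cannot go from $B$ to $E$ and back to $B$, because $R>\diam B$. So almost every needle $I$ has the following two properties:
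\begin{itemize}
\item it continues for length at least $R$ beyond each point of $I\cap B$;
\item almost every point of $I\cap E$ lies at least $R$ beyond each point of $I\cap B$.
\end{itemize}

Let $w$ be the density of $\mu_I$, and suppose that $(\log w)'(t)<-\eps$ at a point $t$ of $I\cap\Omega$. By log-concavity the same inequality holds at all later points. Hence
\[
\mu_I(E)\le w(t+1)\,\frac{e^{-\eps(R-1)}}{\eps}<w(t+1)\le\int_t^{t+1}w\le\mu_I(B).
\]
This contradicts $\int F\,d\mu_I=0$. So $w'\ge-\eps w$ on $I\cap\Omega$.

Let $\psi\in C_c^\infty(\Omega)$ be nonnegative. It vanishes near the far end of $I$, and the boundary term at the near end is nonpositive. Integration by parts therefore gives $\int_I\psi'w\,dt\le\eps\int_I\psi w\,dt$. Integrating over the needles proves (\ref{eq:almost}) for smooth $\psi$. The Lipschitz case follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Open}]
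Take $\theta$ from Lemma \ref{lem:coordinate}. Applying (\ref{eq:almost}) to $\psi e^{\eps\theta}$ shows that $\theta$ is a subharmonic coordinate for the measure $e^{\eps\theta}\mu$. Theorem \ref{thm:subharmonic} applies to this measure. Its Rayleigh quotients on $\Omega$ differ from those of $\mu$ by a factor of at most $e^{\eps\diam\Omega}$. Let $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:Closed}}\label{sec:closed}

We first find an example with boundary. Let $T\subset\R^2$ be the equilateral triangle centered at the origin with inradius $r=2\pi/(3\sqrt3)$. For small $\eps>0$ put
\[
g_\eps=\frac{|dx|^2}{1-\eps|x|^2}+\frac{\eps\,(x\cdot dx)^2}{(1-\eps|x|^2)^2},\qquad V_\eps=\frac34\eps|x|^2 .
\]
This is the Klein model of curvature $-\eps$, so $T$ is a geodesic triangle. The Christoffel symbols are $O(\eps)$. Hence on $T$, for small $\eps$,
\begin{equation}\label{eq:BE}
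\Ric_{g_\eps}+\Hess V_\eps=\frac\eps2\,g_\eps+O(\eps^2)\ge\frac\eps4\,g_\eps .
\end{equation}

\begin{lemma}\label{lem:triangle}
The Neumann eigenvalues of $(T,g_\eps,e^{-V_\eps}\mathrm{vol}_{g_\eps})$ satisfy
\[
\lambda_4/\lambda_2=4+\eps+o(\eps)\qquad\text{as }\eps\to0.
\]
\end{lemma}

\begin{proof}
At $\eps=0$ the spectrum consists of the numbers $i^2+ij+j^2$ with integers $i,j\ge0$ (see \cite{McC}). It begins $0,1,1,3,4,4,7$. Let $s_1,s_2,s_3$ be the barycentric coordinates, with indices modulo $3$, and put
\[
\phi_j=\frac{2\pi}3(s_{j+1}-s_{j+2}+j),\qquad u_m=\sum_{j=1}^3e^{im\phi_j}\quad(m=1,2).
\]
The gradients $\nabla\phi_j$ are unit vectors with sum zero, and $\phi_{j+1}-\phi_j\equiv2\pi s_{j+2}$ modulo $2\pi$. The real and imaginary parts of $u_m$ span the Neumann eigenspace for the eigenvalue $m^2$.

Rotation through $2\pi/3$ multiplies $u_m$ by a nonreal cube root of unity, and it preserves $g_\eps$ and $V_\eps$. So the first-order perturbation is scalar on each of the two eigenspaces. It may thus be computed from the Rayleigh quotient of $u_m$.

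The inverse metric is $I-\eps(|x|^2I+x\otimes x)+O(\eps^2)$. The density of the measure is $1+\frac34\eps|x|^2+O(\eps^2)$. Let $\langle\cdot\rangle$ denote the Euclidean mean over $T$. The logarithmic derivative at $\eps=0$ of the eigenvalue $m^2$ is then
\[
D_m=-\frac{\big\langle\frac14|x|^2m^{-2}|\nabla u_m|^2+m^{-2}|x\cdot\nabla u_m|^2+\frac34|x|^2|u_m|^2\big\rangle}{\langle|u_m|^2\rangle}.
\]
Let $y_j$ and $z_j$ be the components of $x$ along the outer normal and the tangent of the side $s_j=0$. Put $C_j=\cos(2\pi ms_j)$. Expanding the squares gives
\begin{gather*}
|u_m|^2=3+2\sum_jC_j,\qquad m^{-2}|\nabla u_m|^2=3-\sum_jC_j,\\
m^{-2}|x\cdot\nabla u_m|^2=\frac32|x|^2+\frac12\sum_j(z_j^2-3y_j^2)\,C_j .
\end{gather*}
The variable $t=1-s_j$ has density $2t$ on $[0,1]$. Given $t$, we have $y_j=r(3t-2)$, and the mean of $z_j^2$ is $r^2t^2$. With $K=2\pi m$, the integrals of $t\cos Kt$, $t^2\cos Kt$ and $t^3\cos Kt$ over $[0,1]$ are $0$, $2/K^2$ and $3/K^2$. Therefore
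\[
\langle C_j\rangle=0,\qquad\langle y_j^2C_j\rangle=\langle z_j^2C_j\rangle=\frac{6r^2}{K^2}=\frac2{9m^2}.
\]
It follows that
\[
D_m=-\frac32\langle|x|^2\rangle+\frac1{12}\sum_j\big\langle(y_j^2-7z_j^2)C_j\big\rangle=-\frac32\langle|x|^2\rangle-\frac1{3m^2}.
\]
Thus $D_2-D_1=1/4$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Closed}]
Fix $\eps$ so that (\ref{eq:BE}) holds and $\lambda_4>4\lambda_2$ in Lemma \ref{lem:triangle}. Write $g=g_\eps$, $V=V_\eps$ and $\Lambda=\max_T|\nabla V|$. Let $\mathbb H$ be the hyperbolic plane containing $T$.

We use the spectral convergence theorem of Cheeger and Colding \cite[Section 7]{CC}. Suppose that closed manifolds of a fixed dimension with $\Ric\ge0$ and normalized volume converge in the measured Gromov-Hausdorff sense. Then each eigenvalue converges to the corresponding eigenvalue of the limit. When the limit is the weighted triangle, these are its Neumann eigenvalues. So it suffices to approximate the weighted triangle by such manifolds.

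\smallskip\noindent\emph{Step 1: closed weighted manifolds.}
Let $D\subset T$ be a smooth domain close to $T$ whose boundary has positive curvature. In the Klein model, the Euclidean and hyperbolic meanings of this condition agree. The signed distance $d$ to $\partial D$, positive inside, is smooth and concave on a collar $\{|d|\le\tau\}$. Choose a smooth function $\beta$ with
\[
\beta(0)=0,\qquad\beta'>0\ \text{ on }[-\tau,\tau),\qquad\beta=1\ \text{ on }[\tau,\infty),\qquad\beta''\le-\Lambda\beta' .
\]
For instance, take $\beta'$ proportional to $\exp(-\Lambda t-1/(\tau-t))$ for $t<\tau$. Then $h=\beta(d)$ is concave on $D$. For small $\delta>0$ define
\[
\Psi(x,z)=|z|^2-\delta^2h(x),\qquad\Sigma=\{(x,z)\in\overline D\times\R^2:\Psi(x,z)=0\}.
\]
This is a smooth closed convex hypersurface of $\mathbb H\times\R^2$, and we give it the weight $V(x)$.

Let $\mathbf n$ be its outer unit normal, $\kappa_1,\kappa_2,\kappa_3\ge0$ its principal curvatures, and $H$ their sum. For a tangent vector $X$, let $X_1,X_2,X_3$ be its components in the principal directions and $X^h$ its projection to $\mathbb H$. The ambient sectional curvature is nonpositive, so the Gauss equation and (\ref{eq:BE}) give
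\begin{equation}\label{eq:Gauss}
(\Ric_\Sigma+\Hess_\Sigma V)(X,X)\ge\frac\eps4|X^h|^2+\sum_i\kappa_i\,(H-\kappa_i-\partial_{\mathbf n}V)\,X_i^2 .
\end{equation}
Outside the collar $\partial_{\mathbf n}V=0$. Inside it, $|\partial_{\mathbf n}V|\le\Lambda\delta^2\beta'/|\nabla\Psi|$. The second fundamental form is $\Hess\Psi/|\nabla\Psi|$. On unit vectors orthogonal to the level curves of $d$ we have, for small $\delta$,
\[
\Hess\Psi\ge\min(2,-\delta^2\beta'')\ge\Lambda\delta^2\beta' .
\]
So two of the principal curvatures are at least $|\partial_{\mathbf n}V|$, and the sum in (\ref{eq:Gauss}) is nonnegative. Hence
\begin{equation}\label{eq:finiteN}
\Ric_\Sigma+\Hess_\Sigma V\ge\frac1N\,dV\otimes dV
\end{equation}
for a fixed integer $N\ge\max(2,4\Lambda^2/\eps)$.

The fibers of the projection $\Sigma\to\overline D$ have diameter at most $\pi\delta$. Since $h$ is concave, a geodesic of $\overline D$ lifts to a curve that is longer by at most $2\delta$. The volume of $\Sigma$ projects to $2\pi\delta\,(h+\delta^2|\nabla h|^2/4)^{1/2}\mathrm{vol}_g$. Let $\delta\to0$, then $\tau\to0$, then $D\to T$. After normalization of the measures, a diagonal sequence of the weighted manifolds $\Sigma$ converges to the weighted triangle.

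\smallskip\noindent\emph{Step 2: removing the weight.}
Following Lott \cite{Lott}, give $\Sigma\times S^N$ the metric $g_\Sigma+\sigma^2e^{-2V/N}g_{S^N}$. The horizontal Ricci tensor is $\Ric_\Sigma+\Hess_\Sigma V-N^{-1}dV\otimes dV$, which is nonnegative by (\ref{eq:finiteN}). The mixed terms vanish. The vertical Ricci curvature is $(N-1)\sigma^{-2}e^{2V/N}+O(1)$, which is positive for small $\sigma$.

As $\sigma\to0$, these manifolds converge to $\Sigma$ with the normalized measure $e^{-V}\mathrm{vol}_\Sigma$. We obtain closed manifolds of dimension $N+3$ with $\Ric\ge0$ that converge to the weighted triangle. All but finitely many of them satisfy $\lambda_4>4\lambda_2$.
\end{proof}

\section{Applications and extensions}\label{sec:app}

In this section $q=0$, unless stated otherwise.

\subsection{Gaps in the Neumann spectrum}
Take $l=1$ in (\ref{eq:ND}) and use the domain monotonicity of $\lambda_1^D$. Let $j_{\nu,1}$ denote the first positive zero of the Bessel function $J_\nu$.

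\begin{cor}
If an open set $\Omega\subset\R^n$ contains a ball of radius $\rho$, then for every $k\ge0$,
\[
\sqrt{\lambda_{k+1}^N}-\sqrt{\lambda_k^N}\le\sqrt{\lambda_1^D}\le\frac{j_{n/2-1,1}}{\rho}.
\]
\end{cor}

\subsection{Nonpositive curvature}
For domains in the hyperbolic space $\mathbb H^n$, Cheng and Yang \cite{CY09} proved a commutator inequality for the numbers $\lambda_k^D-(n-1)^2/4$. The square roots of these numbers are subadditive.

\begin{cor}
For every open set $\Omega\subset\mathbb H^n$, the sequence
\[
k\mapsto\sqrt{\lambda_k^D-(n-1)^2/4}
\]
is subadditive.
\end{cor}

\begin{proof}
Put $\rho=(n-1)/2$. A Busemann function $\theta$ has $|\nabla\theta|=1$ and $\Delta\theta=2\rho$. So it is a harmonic coordinate for $\mu=e^{-2\rho\theta}\mathrm{vol}$. If $f=e^{-\rho\theta}g$ with $g\in C_c^\infty(\Omega)$ real, then $\int f^2d\mathrm{vol}=\int g^2d\mu$ and
\[
\int|\nabla f|^2\,d\mathrm{vol}=\int\big(|\nabla g|^2-\rho\,\partial(g^2)+\rho^2g^2\big)\,d\mu=\int\big(|\nabla g|^2+\rho^2g^2\big)\,d\mu .
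\]
Apply Theorem \ref{thm:harmonic} to $\mu$.
\end{proof}

On a Cartan-Hadamard manifold the distance from a point is convex, so it is a subharmonic coordinate. Theorem \ref{thm:subharmonic} gives the following.

\begin{cor}
The bounds \eqref{eq:odd} and \eqref{eq:400} hold for every bounded open subset of a Cartan-Hadamard manifold and every $q\ge0$.
\end{cor}

\subsection{Convexity and the Neumann problem}
In one dimension, nonnegative curvature allows $\lambda_l^D$ in (\ref{eq:ND}) to be replaced by $\lambda_l^N$.

\begin{cor}\label{cor:1D}
Let $V$ be smooth and convex on a compact interval, and let $d\mu=e^{-V}dx$. Then $\sqrt{\lambda^N_{k+l}}\le\sqrt{\lambda^N_k}+\sqrt{\lambda^N_l}$ for all $k,l\ge0$.
\end{cor}

\begin{proof}
The map $f\mapsto e^{-V/2}f'$ identifies the nonconstant Neumann eigenfunctions with the Dirichlet eigenfunctions of $-d^2/dx^2+(V')^2/4+V''/2$, and it preserves eigenvalues. This potential is nonnegative, so (\ref{eq:DD}) applies.
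\end{proof}

Lemma \ref{lem:triangle} shows that Corollary \ref{cor:1D} already fails for weighted surfaces with convex boundary and $\Ric_\mu>0$. That example needs a metric of negative curvature, and we have not been able to decide the flat case.

\begin{question}
Are the Neumann frequencies of every bounded convex domain in $\R^n$ subadditive? If so, the equilateral triangle is an equality case for $k=l=2$.
\end{question}

\end{document}
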